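\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Continuity for the Critical $n$-Laplace System with Antisymmetric Potential:\\ the Sharp Lorentz Exponent, $n$-Harmonic Maps and $H$-Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge3$. We study weak solutions $u\in W^{1,n}(B^n,\R^m)$ of
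\[
-\Div\bigl(|\nabla u|^{n-2}\nabla u\bigr)=\Omega\cdot|\nabla u|^{n-2}\nabla u
\]
with $\Omega$ antisymmetric. For every $m\ge2$ we show that the condition $\Omega\in L^{(n,q)}$ forces continuity if and only if $q\le2$. No assumption on the curl of $\Omega$ is needed, and the discontinuous solution for $q>2$ takes values in the plane. The positive statement is a case of a regularity theorem which also covers the two geometric problems behind the system. We obtain that every weakly $n$-harmonic map from $B^n$ into a closed $C^2$ submanifold of $\R^m$, and every weak solution of the $n$-dimensional $H$-system with bounded $H$, is locally of class $C^{1,\alpha}$.
\end{abstract}

\section{Introduction}

By a theorem of H\'elein \cite{Helein}, weakly harmonic maps from a surface into a closed manifold are regular. Rivi\`ere \cite{Riv07} traced this to an algebraic property of the equation: in two dimensions, all $W^{1,2}$ solutions of $-\Delta u=\Omega\cdot\nabla u$ are continuous once $\Omega\in L^2$ is antisymmetric. On the unit ball $B^n\subset\R^n$, $n\ge3$, the conformally invariant counterpart of this system is
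\begin{equation}\label{eq:sys}
-\Div\bigl(|\nabla u|^{n-2}\nabla u\bigr)=\Omega\cdot|\nabla u|^{n-2}\nabla u
\qquad\text{in }\mathcal D'(B^n),
\end{equation}
where, throughout the paper,
\[
u\in W^{1,n}(B^n,\R^m),\qquad \Omega\in L^n(B^n,so(m)\otimes\R^n),\qquad
(\Omega\cdot\xi)^i=\sum_{k=1}^n\sum_{j=1}^m\Omega^{ij}_k\xi^j_k .
\]
Rivi\`ere asked whether such $u$ are continuous \cite[Eq.~(3.23)]{RivSurvey}; see also \cite[Problem~2.5]{SS}. Schlagenhauf \cite{Schl} and, independently, Martino and Schikorra \cite{MS26} showed that they need not be. Their solutions are bounded, take values in $\R^{n+2}$, and have a potential in the Lorentz space $L^{(n,q)}$ for each $q>2$. These examples leave the following questions open, the second of which is the subject of the survey \cite{SS}.

\begin{question}\label{q}
\textup{(a)} Is every solution of \eqref{eq:sys} with $\Omega\in L^{(n,2)}$ continuous?

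\textup{(b)} Are weakly $n$-harmonic maps into arbitrary closed manifolds continuous? Are weak solutions of $n$-dimensional $H$-systems continuous?
\end{question}

The closest result on (a) is due to Martino and Schikorra \cite{MS23}. They prove continuity when $\Omega\in L^{(n,2)}$ and, in addition,
\begin{equation}\label{eq:curl}
\mathcal R_k\Omega_l-\mathcal R_l\Omega_k\in L^{(n,1)}\qquad(1\le k,l\le n),
\end{equation}
where $\mathcal R_k$ are the Riesz transforms. For the linear system $-\Delta u=\Omega\cdot\nabla u$ in dimension $n$, the space $L^{(n,2)}$ is known to be the threshold; see Bayer \cite{Bayer} and the work of Guo and Xiang cited there.

As for (b), $n$-harmonic maps are known to be regular if they minimize the energy \cite{HL}, if the target is a sphere or a homogeneous space \cite{Strz,MY,TW}, if $n$ is even and $u\in W^{n/2,2}$ \cite{MPS}, or if $\nabla u\in L^{(n,2)}$ \cite{MS23}. For $H$-systems the known results require that $H$ be constant or have a decaying derivative, or else they impose a further condition on the solution, such as boundedness, conformality or better integrability. Kolasi\'nski \cite{Kol} recently treated solutions of bounded distortion. His introduction reviews this literature and records that the general problem was open even for bounded Lipschitz $H$.

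We answer both parts of Question \ref{q} affirmatively. The first theorem determines the admissible Lorentz exponents in every target dimension.

\begin{theorem}\label{thm:lorentz}
Let $n\ge3$.
\begin{itemize}
\item[\textup{(i)}] If $u$ solves \eqref{eq:sys} with $\Omega\in L^{(n,2)}(B^n)$, then $u\in C^{0,\alpha}_{\rm loc}(B^n)$ for every $\alpha<1$.
\item[\textup{(ii)}] For $m=2$ there is a bounded solution $U$ of \eqref{eq:sys}, smooth on $B^n\setminus\{0\}$ and without a limit at the origin, with
\[
\nabla U\in\bigcap_{p>1}L^{(n,p)}(B^n),\qquad \Omega\in\bigcap_{q>2}L^{(n,q)}(B^n).
\]
\end{itemize}
Hence, for each $m\ge2$, the condition $\Omega\in L^{(n,q)}$ implies continuity exactly when $q\le2$.
\end{theorem}

Let $\mathcal N\subset\R^m$ be a closed (compact, without boundary) $C^2$ submanifold, and let $\Pi(y)$ be the orthogonal projection onto $T_y\mathcal N$. A map $u\in W^{1,n}(B^n,\mathcal N)$ is \emph{weakly $n$-harmonic} if
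\begin{equation}\label{eq:nharm}
\int_{B^n}|\nabla u|^{n-2}\nabla u\cdot\nabla\bigl(\Pi(u)\varphi\bigr)=0
\qquad\text{for all }\varphi\in C_c^\infty(B^n,\R^m).
\end{equation}
The \emph{$H$-system} for $u\in W^{1,n}(B^n,\R^{n+1})$ is
\begin{equation}\label{eq:H}
-\Div\bigl(|\nabla u|^{n-2}\nabla u\bigr)=H\,\partial_1u\times\dots\times\partial_nu .
\end{equation}
We allow any $H\in L^\infty(B^n)$, which includes bounded Borel functions of $u$.

\begin{theorem}\label{thm:geom}
Let $n\ge3$. Every weakly $n$-harmonic map $u\in W^{1,n}(B^n,\mathcal N)$, and every weak solution of \eqref{eq:H} with bounded $H$, belongs to $C^{1,\alpha}_{\rm loc}(B^n)$ for some $\alpha>0$.
\end{theorem}

Both regularity statements come from one result. For $\xi\in\R^{m\times n}$, let $\sigma(\xi)$ denote the Euclidean distance from $\xi$ to the matrices of rank at most one. We identify vector fields with $1$-forms.

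\begin{theorem}\label{thm:main}
Let $n\ge3$ and let $u$ solve \eqref{eq:sys}. Put $G=g+\Lambda\,\sigma(\nabla u)$, where $0\le g\in L^{(n,2)}(B^n)$ and $\Lambda\ge0$ is a constant. Suppose that some $\Gamma\in L^n(B^n,so(m)\otimes\R^n)$ with $d\Gamma\in L^{n/2}$ satisfies
\begin{equation}\label{eq:structure}
|\Omega-\Gamma|\le G,\qquad |\Gamma\wedge du|+|d\Gamma+\Gamma\wedge\Gamma|\le G\,|\nabla u|\qquad\text{a.e.}
\end{equation}
Then $u\in C^{0,\alpha}_{\rm loc}(B^n)$ for every $\alpha<1$. If moreover $|\Omega|\le C|\nabla u|$, then $\nabla u$ is locally H\"older continuous.
\end{theorem}

\begin{remark}
Theorem \ref{thm:lorentz}(i) is the case $\Gamma=0$, $g=|\Omega|$. It shows that \eqref{eq:curl} is superfluous. Part (ii) lowers the target dimension in \cite{Schl,MS26} from $n+2$ to $2$, which is optimal because $so(1)=\{0\}$.
\end{remark}

\noindent\textbf{Discussion.}
If the $n$-Laplacian of $u$ is only controlled in $L^1$, then $\nabla u$ is only controlled in $L^{(n,\infty)}$, as the profiles $c\log|x-y|$ show. The idea of the proof is that these profiles are the only obstruction to strong estimates. They have rank one, and their flux $|\nabla u|^{n-2}\nabla u$ is the gradient of a Newtonian kernel.

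Lemma \ref{lem:pole} makes this precise for the Laplacian. If $\Delta\psi\in L^1$, then, seen from almost any point, $\nabla\psi$ is the field of a single pole up to an error in the \emph{strong} space $L^{n/(n-1)}$. It follows that the field $h$ defined by $|h|^{n-2}h=\nabla\psi$ is nearly a gradient and nearly of rank one. We then compare $h$ with the gradient of $u$ in a Coulomb gauge, using the monotonicity of the $n$-Laplacian. The comparison sees the potential through a weighted $L^2$ norm, with a weight in $L^{(n/(n-2),\infty)}$. This accounts for the exponent $q=2$. For $n$-harmonic maps the same norm is controlled through the curvature, which vanishes where $\nabla u$ has rank one.

Lemma \ref{lem:pole} was suggested by Stolyarov's proof of Maz'ya's $\Phi$-inequalities \cite{Stol}, which rests on the principle that point masses alone obstruct the endpoint Hardy--Littlewood--Sobolev inequality. We prove the form we need directly. The use of Uhlenbeck's gauge \cite{Uhl82} for antisymmetric potentials is due to Rivi\`ere \cite{Riv07}, and it was applied to \eqref{eq:sys} in \cite{MS23}.

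\section{Construction of the Comparison Field}\label{sec:field}

\subsection{Notation and Standard Tools}

Constants $c,C>0$ depend only on $n$, $m$ and $\Lambda$ unless stated otherwise. We write $\|\cdot\|_p$ and $\|\cdot\|_{(p,q)}$ for Lebesgue and Lorentz norms, $\M$ for the centred maximal operator, and $I_1f=|\cdot|^{1-n}*|f|$. Set
\[
n'=\frac n{n-1},\qquad \theta=2-n'=\frac{n-2}{n-1},\qquad K(x)=\frac{x}{|S^{n-1}|\,|x|^n}.
\]
The map $a(\xi)=|\xi|^{n-2}\xi$ on $\R^{m\times n}$ has the inverse $b(\xi)=|\xi|^{-\theta}\xi$. We use the elementary inequalities
\begin{align}
(a(\xi+\zeta)-a(\xi))\cdot\zeta&\ge c\bigl(|\zeta|^n+|\xi|^{n-2}|\zeta|^2\bigr),\label{eq:mono}\\
|a(\xi+\zeta)-a(\xi)|&\le C\bigl(|\zeta|^{n-1}+|\xi|^{n-2}|\zeta|\bigr),\label{eq:a}\\
|b(\xi+\zeta)-b(\xi)|&\le C|\zeta|\,(|\zeta|+|\xi|)^{-\theta}.\label{eq:b}
\end{align}
The function $\sigma$ is $1$-Lipschitz and invariant under rotations of $\R^m$. It satisfies $\sigma(\xi)\le|\xi|$, and every $2\times2$ minor of $\xi$ is bounded by $C|\xi|\sigma(\xi)$.

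Let $\T=\mathrm{Id}-\nabla\Delta^{-1}\Div$ be the projection onto divergence-free fields on $\R^n$, acting componentwise. It is bounded on $L^p$ for $1<p<\infty$. For compactly supported $f\in L^n$,
\begin{equation}\label{eq:hodge}
|\T f|\le CI_1(df),\qquad |f-\T f|\le CI_1(\Div f),
\end{equation}
provided that $df$, respectively $\Div f$, lies in $L^{n/2}$.

We use H\"older's inequality in Lorentz spaces and the bounds $I_1:L^1\to L^{(n',\infty)}$ and $I_1:L^{(p,q)}\to L^{(np/(n-p),q)}$ for $1<p<n$. A weight $w$ is in $A_1$ if $\fint_Qw\le C\operatorname{ess\,inf}_Qw$ for all cubes $Q$. We need three facts about weights.
\begin{itemize}
\item[(W1)] If $0<\M f<\infty$ a.e.\ and $0<t<1$, then $(\M f)^t\in A_1$, with a constant depending only on $n$ and $t$ \cite{CR}.
\item[(W2)] If $w\in A_1$ and $1<p<\infty$, then $\T$ is bounded on $L^p(w)$, and $\|f\|_{L^p(w)}\le C\|f^\#\|_{L^p(w)}$ for $f\in L^p(w)$. Here $f^\#$ is the Fefferman--Stein sharp function. The bounds depend on $p$, and on $w$ only through its $A_1$ constant \cite[Chapter~7]{Duo}.
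\item[(W3)] If $1<p<n$, $1/q=1/p-1/n$ and $\sup_Q(\fint_Q\varrho^q)^{1/q}(\fint_Q\varrho^{-p'})^{1/p'}<\infty$, then $\|\varrho I_1f\|_q\le C\|\varrho f\|_p$, with $C$ depending only on $n$, $p$ and this supremum \cite{MW}. The condition holds whenever $\varrho^q\in A_1$.
\end{itemize}

\subsection{The Newtonian Field and its Poles}

Fix $s\in(1,n')$, depending only on $n$, and put $\kappa=n/s-(n-1)\in(0,1)$. Since $s(n-1)<n$,
\begin{equation}\label{eq:K}
\Bigl(\fint_{B_r(x)}|K(\cdot-y)|^s\Bigr)^{1/s}\le C\,(r+|x-y|)^{1-n}.
\end{equation}

\begin{lemma}\label{lem:pole}
Let $\nu\in L^1(\R^n,\R^m)$ and $Y=K*\nu=\int\nu(y)\otimes K(\cdot-y)\,dy$. There is a function $D\ge0$ with
\[
\|D\|_{n'}\le C\|\nu\|_1
\]
and the following property. For a.e.\ $x$ there are $F\in\R^m$ and $y\ne x$ such that the field $Y_x=F\otimes K(\cdot-y)$ satisfies
\begin{equation}\label{eq:pole}
\sup_{r>0}\Bigl(\fint_{B_r(x)}|Y-Y_x|^s\Bigr)^{1/s}\le D(x).
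\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=|\nu|\,dy$ and $M=\|\nu\|_1$. We may assume $M>0$, so that $W=I_1\nu$ is positive and finite a.e. Define
\begin{gather*}
d_x(y,y')=\Bigl(\frac{|y-y'|}{|x-y|+|x-y'|}\Bigr)^{\kappa}\le1,\\
J(x)=\iint\frac{d_x(y,y')\,d\mu(y)\,d\mu(y')}{|x-y|^{n-1}|x-y'|^{n-1}}\le W(x)^2.
\end{gather*}

Fix $x$ with $W(x)<\infty$. Given $y\ne x$, put $\ell=|x-y|$ and $F=\int_{B_{\ell/4}(y)}\nu$. For $y'\in B_{\ell/4}(y)$ and all $r>0$,
\[
\Bigl(\fint_{B_r(x)}|K(\cdot-y')-K(\cdot-y)|^s\Bigr)^{1/s}\le C\ell^{1-n}\Bigl(\frac{|y-y'|}{\ell}\Bigr)^\kappa .
\]
For $r\le\ell/2$ this follows from the mean value theorem. For $r>\ell/2$ it follows from the scaling identity $\|K(\cdot-y')-K(\cdot-y)\|_s=C|y-y'|^\kappa$, in which $C$ is finite because $1<s<n'$. For $y'\notin B_{\ell/4}(y)$ we have $d_x(y,y')\ge9^{-\kappa}$, and we use \eqref{eq:K} instead. By Minkowski's inequality, the left side of \eqref{eq:pole} is therefore at most
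\[
C\int d_x(y,y')\,|x-y'|^{1-n}\,d\mu(y').
\]
Choose $y$ so that this expression does not exceed its mean with respect to the probability measure $W(x)^{-1}|x-y|^{1-n}d\mu(y)$. Then \eqref{eq:pole} holds with $D=CJ/W$.

Since $J/W\le W$, we have $D^{n'}\le CJW^{-\theta}$. Fix $y\ne y'$ and write $\rho=|y-y'|$ and $L=|x-y|+|x-y'|\ge\rho$. As $B_\rho(y)\subset B_{2L}(x)$,
\[
W(x)^{-\theta}\le C\mu(B_\rho(y))^{-\theta}L^{n-2}.
\]
The integral
\[
\int_{\R^n}\frac{\rho^\kappa L^{n-2-\kappa}}{|x-y|^{n-1}|x-y'|^{n-1}}\,dx
\]
converges, since its integrand decays like $|x|^{-n-\kappa}$. By scaling it is independent of $y$ and $y'$. Fubini's theorem gives
\[
\int D^{n'}\le C\iint\mu\bigl(B_{|y-y'|}(y)\bigr)^{-\theta}\,d\mu(y')\,d\mu(y)
=CM\int_0^Mt^{-\theta}\,dt\le CM^{n'}.
\]
The equality holds because $\rho\mapsto\mu(B_\rho(y))$ is continuous.
\end{proof}

\subsection{The Weight $w$ and the Field $h$}\label{sec:h}

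In this subsection $\psi\in L^{n/(n-2)}(\R^n,\R^m)$ is any map with
\[
Y=\nabla\psi\in L^{n'}(\R^n),\qquad \nu=\Delta\psi\in L^1(\R^n).
\]
By Liouville's theorem $Y=K*\nu$. Set
\begin{equation}\label{eq:defs}
\begin{gathered}
v=\|\nu\|_1^{1/(n-1)},\qquad h=b(Y)\in L^n,\qquad w=(\M Y)^\theta\in L^{n/(n-2)},\\
\|f\|_w^2=\int w|f|^2,\qquad \E(f)=\|f\|_n^n+\|f\|_w^2 .
\end{gathered}
\end{equation}
Note that $\E(f)<\infty$ for every $f\in L^n$. If $v=0$, then $\psi=0$ and the two lemmas below are immediate. Otherwise $w\in A_1$, with a dimensional constant, by (W1).

Let $D$ be given by Lemma \ref{lem:pole}, so that
\begin{equation}\label{eq:D}
\int D^{n'}\le Cv^n,\qquad \|D^\theta\|_{n/(n-2)}\le Cv^{n-2}.
\end{equation}
Letting $r\to0$ in \eqref{eq:pole} gives $|Y(x)-Y_x(x)|\le D(x)$ a.e. By \eqref{eq:K} and \eqref{eq:pole} we also have $\M Y(x)\le D(x)+C|Y_x(x)|$. Hence
\begin{equation}\label{eq:w}
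|h|^{n-2}\le w\le C(|Y|+D)^\theta\le C\bigl(|h|^{n-2}+D^\theta\bigr).
\end{equation}
The weak type bound $\|Y\|_{(n',\infty)}\le Cv^{n-1}$ yields
\begin{equation}\label{eq:weak}
\|h\|_{(n,\infty)}\le Cv,\qquad \|w\|_{(n/(n-2),\infty)}\le Cv^{n-2}.
\end{equation}

\begin{lemma}\label{lem:weight}
The following estimates hold.
\begin{itemize}
\item[\textup{(a)}] $|\psi|\le Cvw$ a.e., and $\|\psi\|_{L^{n'}(B_1)}\le Cv^{n-1}$.
\item[\textup{(b)}] $\|f\|_w\le Cv^{(n-2)/2}\|f\|_{(n,2)}$.
\item[\textup{(c)}] If $f=0$ outside $B_1$, then $\|I_1f\|_n\le C\|f\|_{n-1}$ and $\|I_1f\|_w\le Cv^{(n-2)/2}\|f\|_{n-1}$.
\item[\textup{(d)}] $\|I_1(f_1f_2)\|_n\le C\|f_1\|_{(n,\infty)}\|f_2\|_n$ and $\|I_1(f_1f_2)\|_w\le C\|f_1\|_{(n,\infty)}\|f_2\|_w$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) we follow Hedberg \cite{Hed}. Since $\int_{B_R(x)}|Y|\le CRv^{n-1}$ for all $R$, splitting the integral at radius $R$ gives
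\[
|\psi(x)|\le CI_1Y(x)\le C\bigl(R\,\M Y(x)+R^{2-n}v^{n-1}\bigr).
\]
The choice $R=v\,\M Y(x)^{-1/(n-1)}$ proves the pointwise bound. The second bound follows from \eqref{eq:weak}, since $n'<n/(n-2)$.

Part (b) is H\"older's inequality combined with \eqref{eq:weak}. Part (c) follows from (b) and from $\|I_1f\|_{(n,2)}\le C\|f\|_{(n/2,2)}\le C\|f\|_{n-1}$, where we used $1<n/2<n-1$.

The first bound in (d) holds because $f_1f_2\in L^{(n/2,n)}$. For the second, (W1) shows that $w^{q/2}\in A_1$ for $n'<q<2/\theta$. By (W3), the operator $f\mapsto w^{1/2}I_1(w^{-1/2}f)$ maps $L^{nq/(n+q)}$ to $L^q$ for these $q$. The interval contains $2$ in its interior, so by Marcinkiewicz interpolation the operator maps $L^{(2n/(n+2),2)}$ to $L^2$. Finally,
\[
\|w^{1/2}f_1f_2\|_{(2n/(n+2),2)}\le C\|f_1\|_{(n,\infty)}\|f_2\|_w.\qedhere
\]
\end{proof}

The norm $\|h\|_n$ is not controlled by $v$. The next lemma shows that the distances from $h$ to rank-one fields and to gradients are controlled by $v$.

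\begin{lemma}\label{lem:h}
We have $\E(\sigma(h))\le Cv^n$ and $\E(\T h)\le Cv^n$.
\end{lemma}

\begin{proof}
The matrix $b(Y_x(x))$ has rank at most one, so \eqref{eq:b} gives $\sigma(h)\le CD(D+|Y|)^{-\theta}$. By \eqref{eq:w} we obtain $\sigma(h)^n+w\,\sigma(h)^2\le CD^{n'}$, and the first claim follows from \eqref{eq:D}.

For the second claim define, for dyadic cubes $Q$ with side length $\ell(Q)$,
\[
\gamma_Q=\inf\Bigl\{\Bigl(\fint_{3Q}|h-h_0|^s\Bigr)^{1/s}:\ h_0\in L^s(3Q),\ dh_0=0\Bigr\},\qquad
\gamma^*(x)=\sup_{Q\ni x}\gamma_Q ,
\]
where $3Q$ is the open concentric cube of triple side length.

\emph{Step 1. For a.e.\ $x$ and every dyadic $Q\ni x$,}
\begin{equation}\label{eq:gamma}
\gamma_Q^n+\gamma_Q^2\fint_Qw\le CD(x)^{n'}.
\end{equation}
Let $Y_x=F\otimes K(\cdot-y)$ and $\lambda=|F|(\ell(Q)+|x-y|)^{1-n}$. The field
\[
b(Y_x)=c\,|F|^{-\theta}F\otimes\nabla\log|\cdot-y|
\]
is a gradient (it is zero if $F=0$), and $|Y_x|\ge c\lambda$ on $3Q$. By \eqref{eq:b},
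\[
|h-b(Y_x)|\le C\min\bigl\{\lambda^{-\theta}|Y-Y_x|,\ |Y-Y_x|^{1-\theta}\bigr\}\qquad\text{on }3Q.
\]
Hence \eqref{eq:pole} gives $\gamma_Q\le CD(x)(D(x)+\lambda)^{-\theta}$.

Next split $Y=Y1_{3Q}+Y1_{\R^n\setminus3Q}$. We apply Kolmogorov's inequality to the maximal function of the first part. For the second part, only radii at least $\ell(Q)$ contribute on $Q$. This gives
\[
\fint_Qw\le C\Bigl(\sup_{R\ge\ell(Q)}\fint_{B_R(x)}|Y|\Bigr)^\theta\le C(D(x)+\lambda)^\theta,
\]
by \eqref{eq:K} and \eqref{eq:pole}. Since $n(1-\theta)=2-\theta=n'$, the two bounds imply \eqref{eq:gamma}.

\emph{Step 2. $\E(\gamma^*)\le Cv^n$.} The bound for $\|\gamma^*\|_n^n$ follows from \eqref{eq:gamma} and \eqref{eq:D}. Since $\gamma_Q\le C\|h\|_n/\ell(Q)$, the set $\{\gamma^*>2^k\}$, $k\in\mathbb Z$, is the disjoint union of the maximal dyadic cubes with $\gamma_Q>2^k$. Let $Q_k(x)$ be the one containing $x$. Then
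\[
\int(\gamma^*)^2w\le C\sum_k4^k\int_{\{\gamma^*>2^k\}}w
=C\int\sum_{k:\,2^k<\gamma^*(x)}4^k\Bigl(\fint_{Q_k(x)}w\Bigr)dx .
\]
Suppose $0<\gamma^*(x)<\infty$, and let $j$ be the largest index in the last sum. For $k\le j$ we have $Q_j(x)\subset Q_k(x)$, so the $A_1$ property gives $\fint_{Q_k(x)}w\le C\fint_{Q_j(x)}w$. The sum is therefore at most
\[
C4^j\fint_{Q_j(x)}w\le C\gamma_{Q_j(x)}^2\fint_{Q_j(x)}w\le CD(x)^{n'},
\]
and we conclude by \eqref{eq:D}.

\emph{Step 3. $(\T h)^\#\le C\gamma^*$ a.e.} Write $e=\T h$, $o_Q=\fint_{3Q}|e-e_{3Q}|$ and $o^*(x)=\sup_{Q\ni x}o_Q$, where $e_{3Q}$ is the mean of $e$ on $3Q$. Then $e^\#\le Co^*$, and $o^*\le C\M e<\infty$ a.e.

Let $Q'$ be the $k$-th dyadic ancestor of $Q$, with $k\ge1$, and let $dh_0=0$ on $3Q'$. The field $e-\T((h-h_0)1_{3Q'})$ has zero divergence and zero curl in $3Q'$, so it is harmonic there. Since $3Q\subset2Q'$, the interior gradient estimate and the $L^s$ bound for $\T$ give
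\[
o_Q\le C2^{-k}o_{Q'}+C2^{kn}\gamma_{Q'} .
\]
Fix $k$ with $C2^{-k}\le\frac12$, take the supremum over $Q\ni x$, and absorb. This shows $o^*\le C\gamma^*$ a.e.

Finally, $e\in L^n\subset L^2(w)$. Applying (W2) with the weights $1$ and $w$, we obtain $\E(e)\le C\E(\gamma^*)\le Cv^n$.
\end{proof}

\section{Regularity}

\subsection{The Gauge $P$ and the Localized PDE}

We use the following version of Uhlenbeck's gauge, and recall her continuity argument \cite{Uhl82}.

\begin{lemma}\label{lem:gauge}
There is $\varepsilon_1>0$ with the following property. If $\Omega\in L^n(B_1,so(m)\otimes\R^n)$ and $\|\Omega\|_n\le\varepsilon_1$, then there is $P\in W^{1,n}(B_1,SO(m))$ such that $A=P\Omega P^{-1}-dP\,P^{-1}$ satisfies
\[
\Div A=0\ \text{ in }B_1,\qquad \|\nabla P\|_n+\|A\|_n\le C\|\Omega\|_n .
\]
\end{lemma}

\begin{proof}
By approximation and weak compactness we may assume that $\Omega$ is bounded. Fix a small $\delta>0$. Call $t\in[0,1]$ good if there is an $SO(m)$-valued $P\in\mathrm{Id}+W_0^{1,2n}$ with $\|\nabla P\|_n\le\delta$ such that $A=tP\Omega P^{-1}-dP\,P^{-1}$ is divergence free. The value $t=0$ is good. For good $t$,
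\[
\Delta P=\Div(tP\Omega)-\sum_kA_k\partial_kP .
\]
For $p\in\{n,2n\}$ we have $L^{np/(n+p)}\subset W^{-1,p}$, and so
\[
\|\nabla P\|_p\le C\|\Omega\|_p+C(\varepsilon_1+\delta)\|\nabla P\|_p .
\]
If $\delta$ and then $\varepsilon_1$ are small, it follows that $\|\nabla P\|_p\le C\|\Omega\|_p$ and $\|\nabla P\|_n\le\delta/2$. In particular the good set is closed.

Now replace $P$ by $e^\phi P$ with $\phi\in W_0^{1,2n}(B_1,so(m))$. The linearization of $\Div A$ at $\phi=0$ is $-\Delta\phi+\sum_k[\partial_k\phi,A_k]$. By the same embedding it is a small perturbation of the isomorphism $-\Delta:W_0^{1,2n}\to W^{-1,2n}$. The implicit function theorem shows that the good set is open. Hence $t=1$ is good.
\end{proof}

Assume the hypotheses of Theorem \ref{thm:main}. They are preserved under translation and dilation. The same is true of the smallness condition
\begin{equation}\label{eq:small}
\|\nabla u\|_{L^n(B)}+\|\Omega\|_{L^n(B)}+\|g\|_{L^{(n,2)}(B)}\le\varepsilon ,
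\end{equation}
which holds on all sufficiently small balls $B\subset B^n$, and of the quantities
\[
\Phi(B_r(x))=\Bigl(\frac1r\int_{B_r(x)}|\nabla u|^{n-1}\Bigr)^{\frac1{n-1}},\qquad
S(B)=\Bigl(\int_B|\nabla u|^{n-2}\sigma(\nabla u)^2\Bigr)^{\frac1n}.
\]

Suppose that \eqref{eq:small} holds on $B_1$, with $\varepsilon\le\min\{1,\varepsilon_1\}$ small. Take $P$ and $A$ from Lemma \ref{lem:gauge}. In pointwise bounds and norms, functions defined on $B_1$ are extended by zero. Fix $\eta\in C_c^\infty(B_{3/4},[0,1])$ with $\eta=1$ on $B_{1/2}$, and $\chi\in C_c^\infty(B_1,[0,1])$ with $\chi=1$ on $B_{3/4}$. Put
\[
Z=\eta P\nabla u,\qquad X=a(Z)=\eta^{n-1}Pa(\nabla u),\qquad \tilde A=\chi A .
\]
The system \eqref{eq:sys} may be tested with maps in $W^{1,n}_0\cap L^\infty$. It therefore gives
\begin{equation}\label{eq:divX}
\Div X=-\tilde A\cdot X+f\quad\text{in }\R^n,\qquad f=Pa(\nabla u)\,\nabla(\eta^{n-1}).
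\end{equation}
Here $f=0$ on $B_{1/2}$ and $\|f\|_1\le C\Phi(B_1)^{n-1}$.

The transformed connection $A^0=P\Gamma P^{-1}-dP\,P^{-1}$ satisfies $|A-A^0|\le G$, and
\[
dA^0+A^0\wedge A^0=P(d\Gamma+\Gamma\wedge\Gamma)P^{-1},\qquad
d(P\,du)=P\,\Gamma\wedge du-A^0\wedge P\,du
\]
in $\mathcal D'(B_1)$. Thus \eqref{eq:structure} implies
\begin{align}
|d(\chi A^0)|&\le C\bigl(|A^0|\,(|\tilde A|+G)+|\nabla u|\,G+|A^0|\bigr),\label{eq:dA}\\
|dZ|&\le C\bigl(|Z|\,(|\tilde A|+G)+|\nabla u|\bigr).\label{eq:dZ}
\end{align}
The $L^n$ norms of $A$, $A^0$ and $G$ are at most $C\varepsilon$.

We now choose $\psi$. Let $\dot W^{1,n'}$ be the space of $\psi\in L^{n/(n-2)}(\R^n,\R^m)$ with $\nabla\psi\in L^{n'}$, normed by $\|\nabla\psi\|_{n'}$. Write $(\tilde A\psi)_k=\tilde A_k\psi$. Sobolev's inequality gives $\|\tilde A\psi\|_{n'}\le C\varepsilon\|\nabla\psi\|_{n'}$. By the contraction principle there is $\psi\in\dot W^{1,n'}$ with $\nabla\psi=(\mathrm{Id}-\T)(X+\tilde A\psi)$. For $Y=\nabla\psi$ this means
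\begin{equation}\label{eq:psi}
\Div(X-Y+\tilde A\psi)=0 .
\end{equation}
Since $\Div A=0$, we find from \eqref{eq:divX} that
\begin{equation}\label{eq:nu}
\nu=\Delta\psi=f-\tilde A\cdot(X-Y)+(\nabla\chi\cdot A)\psi\in L^1(\R^n).
\end{equation}
Section \ref{sec:h} therefore applies to $\psi$. With the notation \eqref{eq:defs}, define
\[
z=Z-h\in L^n(\R^n),\qquad V=v+\E(z)^{1/n}+S(B_1)+\Phi(B_1)<\infty .
\]
By \eqref{eq:a}, \eqref{eq:w} and \eqref{eq:weak},
\begin{equation}\label{eq:XY}
|X-Y|\le C\bigl(|z|^{n-1}+w|z|\bigr),\qquad \|Z\|_{(n,\infty)}\le CV .
\end{equation}

\subsection{The Comparison Estimate}

\begin{lemma}\label{lem:errors}
If $\varepsilon$ is small enough, then
\begin{align}
\|G\|_w+\|\tilde A\|_w&\le C\varepsilon V^{(n-2)/2},\label{eq:e1}\\
\E(\T Z)&\le CV^{n-2}\bigl(\varepsilon V+\Phi(B_1)\bigr)^2,\label{eq:e2}\\
\|\nu-f\|_1&\le C\varepsilon V^{n-1}.\label{eq:e3}
\end{align}
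\end{lemma}

\begin{proof}
By \eqref{eq:w} we have $w\le C(|\nabla u|^{n-2}+|z|^{n-2}+D^\theta)$ on $B_1$. Also $\|\sigma(\nabla u)\|_n\le S(B_1)\le\varepsilon$. H\"older's inequality and \eqref{eq:D} give
\[
\|\sigma(\nabla u)\|_w^2\le CS(B_1)^n+CV^{n-2}S(B_1)^2\le C\varepsilon^2V^{n-2}.
\]
Together with Lemma \ref{lem:weight}(b) for $g$, this bounds $\|G\|_w$.

Next write
\[
\tilde A=(\tilde A-\T\tilde A)+\T(\chi A^0)+\T\bigl(\chi(A-A^0)\bigr).
\]
We estimate the first two terms by \eqref{eq:hodge}, using $\Div\tilde A=\nabla\chi\cdot A$ and \eqref{eq:dA}, and the third by (W2). Lemma \ref{lem:weight}(c),(d) then gives
\begin{align*}
\|\tilde A\|_w&\le Cv^{(n-2)/2}\bigl(\|A\|_n+\|A^0\|_n\bigr)+C\|A^0\|_n\bigl(\|\tilde A\|_w+\|G\|_w\bigr)+C\bigl(\|\nabla u\|_n+1\bigr)\|G\|_w\\
&\le C\varepsilon V^{(n-2)/2}+C\varepsilon\|\tilde A\|_w .
\end{align*}
The last term is finite and can be absorbed. This proves \eqref{eq:e1}.

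In the same way, \eqref{eq:hodge}, \eqref{eq:dZ} and Lemma \ref{lem:weight}(c),(d) give
\begin{align*}
\|\T Z\|_n&\le C\|Z\|_{(n,\infty)}\bigl(\|\tilde A\|_n+\|G\|_n\bigr)+C\Phi(B_1),\\
\|\T Z\|_w&\le C\|Z\|_{(n,\infty)}\bigl(\|\tilde A\|_w+\|G\|_w\bigr)+Cv^{(n-2)/2}\Phi(B_1).
\end{align*}
With \eqref{eq:XY} and \eqref{eq:e1} this proves \eqref{eq:e2}. Finally, by \eqref{eq:nu} and \eqref{eq:XY},
\[
\|\nu-f\|_1\le C\|\tilde A\|_n\|z\|_n^{n-1}+C\|\tilde A\|_w\|z\|_w+C\|A\|_n\|\psi\|_{L^{n'}(B_1)} .
\]
Since $\|z\|_w\le V^{n/2}$, estimate \eqref{eq:e3} follows from \eqref{eq:e1} and Lemma \ref{lem:weight}(a).
\end{proof}

\begin{proposition}\label{prop:comp}
For every $\delta\in(0,1)$ there are $\varepsilon_\delta>0$ and $C_\delta$ such that, if \eqref{eq:small} holds on $B_1$ with $\varepsilon\le\varepsilon_\delta$, then
\begin{equation}\label{eq:comp}
v+\E(z)^{1/n}+S(B_{1/2})\le\delta S(B_1)+C_\delta\Phi(B_1).
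\end{equation}
\end{proposition}

\begin{proof}
Write $\Phi=\Phi(B_1)$. By \eqref{eq:w} and \eqref{eq:D},
\[
\|z\|_w^2\le C\int|h|^{n-2}|z|^2+Cv^{n-2}\|z\|_n^2 .
\]
Since $X=a(h+z)$ and $Y=a(h)$, the monotonicity \eqref{eq:mono} and Young's inequality yield
\begin{equation}\label{eq:coerc}
\E(z)\le Cv^n+C\int(X-Y)\cdot z .
\end{equation}
The field in \eqref{eq:psi} is divergence free and lies in $L^{n'}$, so it annihilates the gradient $z-\T z\in L^n$. Hence
\[
\int(X-Y)\cdot z=\int(X-Y)\cdot\T z-\int\tilde A\psi\cdot(z-\T z).
\]
By \eqref{eq:XY} and the bound $|\psi|\le Cvw$, the right side is at most
\[
C\|z\|_n^{n-1}\|\T z\|_n+C\|z\|_w\|\T z\|_w+Cv\|\tilde A\|_w\bigl(\|z\|_w+\|\T z\|_w\bigr).
\]
We insert this into \eqref{eq:coerc} and use Young's inequality again. As $\T z=\T Z-\T h$, Lemmas \ref{lem:h} and \ref{lem:errors} give
\begin{equation}\label{eq:Ez}
\E(z)\le C\bigl(v^n+\E(\T z)+v^2\|\tilde A\|_w^2\bigr)\le Cv^n+CV^{n-2}(\varepsilon V+\Phi)^2 .
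\end{equation}
By \eqref{eq:e3},
\begin{equation}\label{eq:v}
v^{n-1}=\|\nu\|_1\le C\Phi^{n-1}+C\varepsilon V^{n-1}.
\end{equation}
On $B_{1/2}$ we have $|\nabla u|=|Z|$ and $\sigma(\nabla u)=\sigma(Z)\le\sigma(h)+|z|$. Therefore, by Lemma \ref{lem:h},
\begin{equation}\label{eq:S}
S(B_{1/2})^n\le C\int\bigl(w+|z|^{n-2}\bigr)\bigl(\sigma(h)+|z|\bigr)^2\le C\bigl(v^n+\E(z)\bigr).
\end{equation}

Let $L$ be the left side of \eqref{eq:comp}. Since $\Phi\le V$, estimates \eqref{eq:Ez}--\eqref{eq:S} imply
\[
L\le C\varepsilon^{1/(n-1)}V+CV^{1-2/n}\Phi^{2/n}\le\tfrac\delta2V+C_\delta\Phi
\]
for $\varepsilon\le\varepsilon_\delta$. As $V\le L+S(B_1)+\Phi$ and $L<\infty$, this proves \eqref{eq:comp}.
\end{proof}

\subsection{Decay and the Proof of Theorem \ref{thm:main}}

\begin{proposition}\label{prop:decay}
There are $\varepsilon_0,r_0>0$, depending only on $n,m,\Lambda$, with the following property. If \eqref{eq:small} holds on $B_2$ with $\varepsilon\le\varepsilon_0$, then $\Phi(B_r)\le\frac12\Phi(B_2)$ for some $r\in[r_0,\frac14]$.
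\end{proposition}

\begin{proof}
We first remove $S$ from the right side of \eqref{eq:comp} by a standard covering argument. Let
\[
\Sigma=\sup\{rS(B_r(x)):B_{2r}(x)\subset B_2\}<\infty .
\]
Cover such a ball $B_r(x)$ by at most $C(n)$ balls $B_{r/4}(x_i)$ with $x_i\in B_r(x)$. The balls $B_{r/2}(x_i)$ are again admissible in the supremum, and $r\Phi(B_{r/2}(x_i))\le C\Phi(B_2)$. Applying the rescaled estimate \eqref{eq:comp} on each of them gives $\Sigma\le C\delta\Sigma+CC_\delta\Phi(B_2)$. Fix $\delta$ with $C\delta\le\frac12$. Then $S(B_1)\le\Sigma\le C\Phi(B_2)$. For the construction on $B_1$, \eqref{eq:comp} now gives
\begin{equation}\label{eq:V}
V\le C\Phi(B_2),
\end{equation}
with $C$ independent of $\varepsilon\le\varepsilon_\delta$.

Let $r\le\frac14$. On $B_r$ we have $|\nabla u|^{n-1}\le C(|Y|+|z|^{n-1})$. Write $Y=K*f+K*(\nu-f)$. Since $f=0$ on $B_{1/2}$, \eqref{eq:e3} gives
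\[
\frac1r\int_{B_r}|Y|\le Cr^{n-1}\|f\|_1+C\|\nu-f\|_1\le C(r^{n-1}+\varepsilon)V^{n-1}.
\]
Let $\tau\in(0,\frac14]$ and $N\in\mathbb N$. Because $\|z\|_n\le V$, one of the radii $r\in\{\tau,\tau^2,\dots,\tau^N\}$ satisfies $\int_{B_r\setminus B_{\tau r}}|z|^n\le V^n/N$. For this radius, H\"older's inequality on $B_r\setminus B_{\tau r}$ and on $B_{\tau r}$ gives
\[
\frac1r\int_{B_r}|z|^{n-1}\le C\bigl(N^{-1/n'}+\tau\bigr)V^{n-1}.
\]
By \eqref{eq:V} we conclude that
\[
\Phi(B_r)^{n-1}\le C\bigl(\tau+N^{-1/n'}+\varepsilon\bigr)\Phi(B_2)^{n-1}.
\]
Choose $\tau$, $1/N$ and $\varepsilon_0$ small, and put $r_0=\tau^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B_R=B_R(x_0)\subset B^n$ be a ball on which \eqref{eq:small} holds with $\varepsilon=\varepsilon_0$. Iterating Proposition \ref{prop:decay}, we find $\alpha_0>0$ such that
\[
\Phi(B_r(x))\le C(r/R)^{\alpha_0}\Phi(B_R)\qquad\text{for }x\in B_{R/2},\ r\le R/2 .
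\]
By Morrey's Dirichlet growth theorem, $u$ is H\"older continuous on $B_{R/2}$ and
\[
\osc_{B_{R/2}}u\le C\Phi(B_R)\le C\|\nabla u\|_{L^n(B_R)} .
\]

The rest is a standard perturbation argument. Let $\bar u$ minimize the $n$-energy in $u+W_0^{1,n}(B_{R/2},\R^m)$. Projection onto a closed ball containing $u(B_{R/2})$ does not increase the energy, so uniqueness gives $|u-\bar u|\le2\osc_{B_{R/2}}u$. Testing both equations with $u-\bar u$ and using \eqref{eq:mono}, we get
\begin{equation}\label{eq:repl}
\int_{B_{R/2}}|\nabla u-\nabla\bar u|^n\le C\|\Omega\|_{L^n(B_R)}\int_{B_R}|\nabla u|^n .
\end{equation}
By Uhlenbeck's theorem \cite{Uhl77}, there is $\beta=\beta(n,m)\in(0,1)$ such that
\[
\sup_{B_{R/4}}|\nabla\bar u|+R^\beta[\nabla\bar u]_{C^{0,\beta}(B_{R/4})}\le C\Bigl(\fint_{B_{R/2}}|\nabla\bar u|^n\Bigr)^{1/n}.
\]
Consequently
\[
\int_{B_r}|\nabla u|^n\le C\bigl((r/R)^n+\|\Omega\|_{L^n(B_R)}\bigr)\int_{B_R}|\nabla u|^n\qquad(r\le R).
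\]
Since $\|\Omega\|_{L^n(B_R)}\to0$ uniformly as $R\to0$, iteration gives $\int_{B_r}|\nabla u|^n\le Cr^{n\alpha}$ for every $\alpha<1$, locally uniformly in the centre. From here on $C$ may depend on $u$, $\Omega$, $\alpha$ and the compact set of centres. Thus $u\in C^{0,\alpha}_{\rm loc}$.

If $|\Omega|\le C|\nabla u|$, the right side of \eqref{eq:repl} is at most $CR^{(n+1)\alpha}$. For $r=R^{1+1/(2n)}\le R/4$ we obtain
\[
\fint_{B_r}|\nabla u-(\nabla u)_{B_r}|^n\le CR^{(n+1)\alpha-n-1/2}+CR^{\beta/2-n(1-\alpha)} .
\]
Both exponents are positive when $\alpha$ is close to $1$. By Campanato's criterion, $\nabla u$ is locally H\"older continuous.
\end{proof}

\subsection{The Geometric Systems and their Potentials}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Let $u$ be weakly $n$-harmonic. Extend $\Pi$ to a compactly supported $C^1$ map on $\R^m$, and set $R=2\Pi(u)-\mathrm{Id}\in W^{1,n}\cap L^\infty$. Then $R$ is symmetric, $R^2=\mathrm{Id}$ and $R\,du=du$. The form
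\[
\Gamma=\tfrac12R\,dR=-\tfrac12dR\,R
\]
is antisymmetric, and $|\Gamma|\le C_{\mathcal N}|\nabla u|$. Equation \eqref{eq:nharm} reads
\[
-\Div a(\nabla u)=-\tfrac12dR\cdot a(\nabla u)=\Gamma\cdot a(\nabla u),
\]
which is \eqref{eq:sys} with $\Omega=\Gamma$. Differentiating $R\,du=du$ gives $dR\wedge du=0$, and so $\Gamma\wedge du=0$. Moreover, $d\Gamma=\frac12dR\wedge dR\in L^{n/2}$ and $\Gamma\wedge\Gamma=-\frac14dR\wedge dR$. Hence
\[
d\Gamma+\Gamma\wedge\Gamma=\tfrac14dR\wedge dR=\sum_{i,j=1}^m\partial_i\Pi(u)\,\partial_j\Pi(u)\,du^i\wedge du^j .
\]
The coefficients of $du^i\wedge du^j$ are $2\times2$ minors of $\nabla u$. The right side is therefore bounded by $C_{\mathcal N}|\nabla u|\,\sigma(\nabla u)$, and Theorem \ref{thm:main} applies with $g=0$.

Now let $u$ solve \eqref{eq:H}, and denote the right side by $F$. Then $F\perp\partial_ku$ for all $k$. Expanding the $n\times n$ minors in terms of $2\times2$ minors gives $|F|\le C\|H\|_\infty|\nabla u|^{n-1}\sigma(\nabla u)$. Define
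\[
\Omega_k=|\nabla u|^{-n}\bigl(F\otimes\partial_ku-\partial_ku\otimes F\bigr),
\]
with $\Omega_k=0$ where $\nabla u=0$. Then $\Omega\cdot a(\nabla u)=F$ and $|\Omega|\le C\|H\|_\infty\sigma(\nabla u)$. Theorem \ref{thm:main} applies with $\Gamma=0$ and $g=0$.
\end{proof}

\section{Construction of a Discontinuous Solution in the Plane}

It remains to prove Theorem \ref{thm:lorentz}(ii). The mechanism is that of \cite{Schl,MS26}: a slowly winding circle is given an angular perturbation whose gradient is smaller by the factor $(\log\frac1{|x|})^{-1/2}$. In those papers the perturbation is a multiple of the immersion $x/|x|$. A scalar perturbation must have critical points on the sphere, and we correct the phase to deal with them.

\subsection{The Map $U$ and its Phase Correction}

Identify $\R^2$ with $\mathbb C$. For a large constant $T$, put
\[
t=T+\log\frac1{|x|},\qquad y=\frac{x_1}{|x|}=\cos\vartheta,\quad\vartheta\in[0,\pi].
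\]
Define functions of $t$ by
\[
\lambda=t^{-3/2},\qquad E_\pm=\lambda_t^2+(1\pm\lambda)^2t^{-2},\qquad
\beta_\pm=\frac{t\,\partial_t(\lambda^2-E_\pm)}{4(1\pm\lambda)^2},
\]
and set
\[
U=\rho\,e^{i\Theta},\qquad \rho=1+\lambda y,\qquad
\Theta=\log t+(1-y^2)\Bigl(\frac{1+y}2\beta_++\frac{1-y}2\beta_-\Bigr).
\]
The map $U$ is bounded and smooth on $B^n\setminus\{0\}$. Since $U-e^{i\log t}\to0$ as $x\to0$, it has no limit at the origin.

By conformal invariance we may compute on the cylinder $(T,\infty)\times S^{n-1}$. A subscript $S$ marks derivatives on the sphere. We write $O(t^{-k})$ for a quantity whose $j$-th $t$-derivative has $C^l(S^{n-1})$ norm at most $C_{j,l}t^{-k-j}$ for all $j,l$. Then $\beta_\pm=O(t^{-2})$, and
\begin{align*}
E&:=|U_t|^2=\rho_t^2+\rho^2\Theta_t^2=t^{-2}+O(t^{-3}),\\
\zeta&:=\langle U_t,\nabla_SU\rangle=\rho_t\nabla_S\rho+\rho^2\Theta_t\nabla_S\Theta=O(t^{-3}),\\
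N&:=|\nabla U|^2=E+|\nabla_S\rho|^2+\rho^2|\nabla_S\Theta|^2=t^{-2}+O(t^{-3}).
\end{align*}
Introduce the normalized $n$-tension field
\[
\tau=|\nabla U|^{2-n}\Div\bigl(|\nabla U|^{n-2}\nabla U\bigr)=\Delta U+\frac{n-2}{2N}\nabla N\cdot\nabla U .
\]

\begin{lemma}\label{lem:tension}
If $T$ is large, then $|\langle\tau,U_t\rangle|+|\langle\tau,U_\vartheta\rangle|\le Ct^{-3}\sin\vartheta$.
\end{lemma}

\begin{proof}
Direct differentiation gives $|\tau|\le Ct^{-3/2}$ and $|U_\vartheta|\le Ct^{-3/2}\sin\vartheta$, which bounds the second term. For the first,
\[
\langle\tau,U_t\rangle=E_t+\Div_S\zeta-\tfrac12N_t+\frac{n-2}{2N}\bigl(EN_t+\zeta\cdot\nabla_SN\bigr)=O(t^{-3}).
\]
At the poles $y=\pm1$ we have $\nabla_Sy=0$, $\Delta_Sy=\mp(n-1)$ and $\partial_y\Theta=\mp2\beta_\pm$. There $N=E=E_\pm$ and $\zeta=0$, so
\[
\langle\tau,U_t\rangle=(n-1)\Bigl(\tfrac12\partial_tE_\pm-\lambda\lambda_t+\frac{2(1\pm\lambda)^2}{t}\beta_\pm\Bigr)=0
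\]
by the choice of $\beta_\pm$. Thus $\langle\tau,U_t\rangle$ vanishes at both poles and has spherical gradient at most $Ct^{-3}$. This gives the claim.
\end{proof}

\subsection{The Potential $\Omega$ and the Equation across the Origin}

\begin{proof}[Proof of Theorem \ref{thm:lorentz}\textup{(ii)}]
For large $T$,
\[
\det(U_t,U_\vartheta)=\rho\sin\vartheta\,\bigl(\lambda\Theta_t-\lambda_ty\,\partial_y\Theta\bigr)\ge\tfrac12t^{-5/2}\sin\vartheta .
\]
Away from the poles there are therefore unique real functions $\omega_1,\omega_2$ with
\[
-\tau=i(\omega_1U_t+\omega_2U_\vartheta).
\]
Taking scalar products with $U_\vartheta$ and $U_t$ and using Lemma \ref{lem:tension}, we get $|\omega_1|+|\omega_2|\le Ct^{-1/2}$. Regard multiplication by $i$ as an element of $so(2)$, and put $\Omega=i(\omega_1\,dt+\omega_2\,d\vartheta)$. Then \eqref{eq:sys} holds a.e.\ in $B^n\setminus\{0\}$. As $U$ is smooth there, it also holds in $\mathcal D'(B^n\setminus\{0\})$. In the Euclidean metric,
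\[
|\nabla U|\le\frac C{|x|\,t},\qquad |\Omega|\le\frac C{|x|\,t^{1/2}} .
\]
The function $|x|^{-1}t^{-k}$ belongs to $L^{(n,q)}(B^n)$ when $kq>1$. This gives the stated integrability, and in particular $U\in W^{1,n}(B^n)$ and $\Omega\in L^n(B^n)$.

To remove the origin, multiply a test function $\varphi$ by a cutoff that vanishes on $B_r$, equals $1$ outside $B_{2r}$, and has gradient at most $C/r$. The term containing the gradient of the cutoff is bounded by $C\|\varphi\|_\infty\|\nabla U\|_{L^n(B_{2r})}^{n-1}$, which tends to $0$ with $r$. The other terms converge by dominated convergence. Hence \eqref{eq:sys} holds in $\mathcal D'(B^n)$.

For $m>2$ one appends zero components to $U$ and $\Omega$, which gives the last assertion of Theorem \ref{thm:lorentz}.
\end{proof}

\end{document}
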